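# Polynomially bounded independence fools polynomial threshold functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $(d/\varepsilon)^{O(1)}$-wise independence $\varepsilon$-fools every degree-$d$ polynomial threshold function on the Boolean cube, for any number of variables and arbitrary real weights. The same holds in Gaussian space. The previous bound, due to Kane, was doubly exponential in $d$. As a consequence, Boolean polynomial threshold functions have a pseudorandom generator with seed length $(d/\varepsilon)^{O(1)}\log n$, where earlier generators needed seed length exponential in $d$. Another consequence is that polylogarithmic independence fools a threshold gate applied to $\mathsf{AC}^0$ circuits.

## 1. Introduction

A degree-$d$ *polynomial threshold function* (PTF) is a function $\mathbf 1[p(x)>0]$, where $p$ is a real polynomial of degree at most $d$. A distribution $\mu$ on $\{\pm1\}^n$ is *$k$-wise independent* if any $k$ or fewer coordinates are jointly uniform. It *$\varepsilon$-fools* $f$ if $\mathbb E_\mu f$ is within $\varepsilon$ of the uniform mean $\mathbb Ef$.

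### Previous results

**Bounded independence.** For $d=1$, independence $\tilde O(\varepsilon^{-2})$ suffices, and this is tight up to logarithms [DGJSV]. For $d=2$, $\tilde O(\varepsilon^{-9})$ suffices [DKN]. For general $d$, Kane [K1] proved the bound $O_d(\varepsilon^{-2^{O(d)}})$ in Gaussian space and sketched an extension to the cube. He asked whether $O_d(\varepsilon^{-\mathrm{poly}(d)})$ is possible, and suggested that the truth is $O(d^2\varepsilon^{-2})$.

Kane's theorem was extended to approximate moment matching in [STW]. Klivans, Stavropoulos and Vasilyan [KSV] recently obtained a Gaussian bound that is polynomial in $d$ and in the intrinsic dimension of $p$. They record the dimension-free bound as still at least doubly exponential in $d$. For arbitrary functions of $s$ halfspaces, the bound of [GOWZ] is exponential in $s$; it is made polynomial in Gaussian space in [KSV].

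**Other generators.** On the cube, Meka and Zuckerman [MZ] achieve seed length $(d/\varepsilon)^{O(d)}\log n$. Kane [K2] achieves $A(d)\varepsilon^{-O(1)}\log n$ with a rapidly growing $A$. Neither is nontrivial for $d\ge\log n$. In Gaussian space, seed length $\mathrm{poly}(d/\varepsilon)\log n$ is known [OST, KM, YZ]. Those generators add many independent samples, so they do not apply to the cube or to a single $k$-wise independent sample. For a threshold of $\mathsf{AC}^0$ circuits of size $S$, the best seed length I know of is $2^{O(\sqrt{\log S})}+\mathrm{polylog}(1/\varepsilon)$ [ST].

### New results

**Theorem 1.** *There is an absolute constant $c$ with the following property. Let $d,s\ge1$ and $0<\varepsilon\le\frac12$. Let $p_1,\dots,p_s$ be real polynomials of degree at most $d$, let $\Phi:\{0,1\}^s\to\{0,1\}$ be arbitrary, and put*
$$f=\Phi(\mathbf 1[p_1>0],\dots,\mathbf 1[p_s>0]).$$
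*If $k\ge(ds/\varepsilon)^c$, then every $k$-wise independent distribution on $\{\pm1\}^n$ $\varepsilon$-fools $f$.*

The standard construction of $k$-wise independent bits therefore gives an explicit generator with seed length $(ds/\varepsilon)^{O(1)}\log n$.

**Corollary 2.** *Let $f$ be as above, viewed on $\mathbb R^n$, and let $G$ be a standard Gaussian vector. There are polynomials $q_-\le f\le q_+$ of degree $k=(ds/\varepsilon)^{O(1)}$ with $\mathbb E[q_+(G)-q_-(G)]\le\varepsilon$. Hence $|\mathbb Ef(X)-\mathbb Ef(G)|\le\varepsilon$ whenever $X$ matches the moments of $G$ up to degree $k$. In particular, this holds for $k$-wise independent Gaussians.*

**Corollary 3.** *A threshold gate with arbitrary real weights, applied to at most $S$ circuits in $\mathsf{AC}^0$ of size $S$ and depth $D$, is $\varepsilon$-fooled by $(\log(S/\varepsilon))^{O(D)}\varepsilon^{-O(1)}$-wise independence.*

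Polynomial dependence on $d$, $s$ and $1/\varepsilon$ is necessary, by the parity of $ds$ bits and the lower bound in [DGJSV]. Our exponent $c$ is large and is not optimized. The sharp bound $O(d^2\varepsilon^{-2})$ remains open.

### Outline

We first show that $p$ is nearly constant, in the multiplicative sense, on a random subcube with a $1/\mathrm{poly}(d/\varepsilon)$ fraction of free coordinates (§3). Averaging over subcubes gives, for each scale $t$, a cutoff $g$ that localizes to $p\approx t$ and has exponentially small Fourier tails. Fourier truncation, written $\Theta$, is almost multiplicative on such functions, even under $\mu$ (§5).

It remains to prove that $p\approx\Theta(gp)/\Theta g$ at $\mu$-typical points where $\Theta g$ is not small. This is the main difficulty, because $p$ may be arbitrarily larger than $t$ off the support of $g$. We construct a Markov chain on subcubes that starts from $\mu$, keeps the size of $p$ under control, and ends at a distribution dominated by a bounded multiple of the uniform one. A discrepancy at the start would survive to the end, where there is none (§6–7). Section 4 lets the chain move only $\exp(\mathrm{poly}(d/\varepsilon))$ coordinates, which removes all dependence on $n$.

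The combination of algebraic identities with exponentially accurate $L^2$ approximation is inspired by Bazzi [Baz], Razborov [Raz] and Braverman [Bra].

## 2. Conventions and tools

Unmarked expectations over the cube are uniform, and $\|f\|$ is the uniform $L^2$ norm. We write $f^{\le D}$ and $f^{>D}$ for the parts of $f$ of Fourier degree at most $D$ and more than $D$. Each occurrence of $\mathrm{poly}(\cdot)$ is a polynomial with absolute constants.

A *$\delta$-random set* contains each coordinate independently with probability $\delta$. The *subcube* $[x,F]$ consists of the points that agree with $x$ outside $F$. Its coordinates in $F$ are *free*. A *$\delta$-random subcube* has $x$ uniform and $F$ an independent $\delta$-random set. We write $f_C$ for the restriction of $f$ to a subcube $C$, and $\|f\|_C$ for its $L^2$ norm there. For fixed $T\subseteq F$,
$$\mathbb E_x\,\widehat{f_{[x,F]}}(T)^2=\sum_{S:\,S\cap F=T}\hat f(S)^2. \tag{1}$$

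We use two forms of hypercontractivity [O'D, Chapters 9–10].

**(H1)** For $q\ge2$, $\|f\|_q^2\le\sum_S(q-1)^{|S|}\hat f(S)^2$. Consequently, a sum $X$ of squares of polynomials of degree at most $d$ satisfies $\|X\|\le3^d\,\mathbb EX$.

**(H2)** Consider a product of finite probability spaces whose atoms have mass at least $\lambda$. If $q>2$ and $0\le\rho\le\lambda^{1/2-1/q}/\sqrt{q-1}$, the noise operator satisfies $\|T_\rho f\|_2\le\|f\|_{q/(q-1)}$.

We also use a recent estimate from Grebennikov's note [Gre, Lemma 2.1], where it is credited to GPT-6 Pro. We recall its short proof.

**Lemma 4.** *If $\varphi=P/Q$, where $P,Q$ have degree at most $D$ and $Q$ has no zero on the cube, then $\sum_S\sqrt{|S|}\,\hat\varphi(S)^2=O(D\|\varphi\|_\infty^2)$.*

*Proof.* In the Fourier basis, multiplication by $\varphi$ has entries $\hat\varphi(S\triangle T)$ and operator norm $\|\varphi\|_\infty$. Its block with $|T|\le j<|S|$ annihilates $Qu$ whenever $\deg u\le j-D$. So this block has rank at most $\sum_{j-D<i\le j}\binom ni$, and the sum of its squared entries is at most $\|\varphi\|_\infty^2$ times that rank. Summing over $j$ and dividing by $2^n$ gives
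$$\sum_S\hat\varphi(S)^2\,\mathbb E\max\Big(0,\sum_{i\in S}x_i\Big)\le D\|\varphi\|_\infty^2 .$$
The expectation is $\Omega(\sqrt{|S|})$. ∎

## 3. Polynomials are nearly constant on random subcubes

In §3 and §4, $p$ has degree at most $d$ and no zero on the cube. The *mean degree* of a nonzero function $q$ is
$$\mathrm{md}(q)=\sum_S|S|\,\hat q(S)^2/\|q\|^2 .$$
Note that $\operatorname{Var}q\le\mathrm{md}(q)\|q\|^2$.

The next statement is a restriction lemma with polynomial dependence on $d$. Compare [KKL], where the dependence is exponential, and the Gaussian results in [OST, KM].

**Theorem 5.** *For a $\delta$-random subcube $C$, $\ \mathbb E\,\mathrm{md}(p_C)=O(d^3\delta^{1/9})$.*

*Proof.* Let $e(t)$ denote this expectation at density $t$. Let $C=[x,J]$ be $t$-random, let $K$ be a $\theta$-random subset of $J$, and put $I=J\setminus K$. Obtain $x'$ from $x$ by resampling the coordinates in $K$. Define
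$$\varphi(x)=\mathrm{md}(p_{[x,I]}),\qquad W(x)=\|p\|^2_{[x,I]}/\|p\|_C^2 .$$
By (1),
$$\mathbb E[W\mid C,K]=1,\qquad \mathbb E[W\varphi\mid C,K]=\sum_S|S\setminus K|\,\widehat{p_C}(S)^2/\|p\|_C^2 .$$
Hence $\mathbb E[W(x)\varphi(x)]=(1-\theta)e(t)$, while $\mathbb E[W(x)\varphi(x')]=e((1-\theta)t)$. We bound the difference.

Split $p_C$ into the monomials with at most one variable from $K$ and the remaining monomials. This gives $W\le2W_1+2W_2$, where $W_1,W_2$ are the squared norms of the two parts on $[x,I]$, divided by $\|p\|_C^2$. We have $\mathbb EW_1^2\le9$ by (H1), and $\mathbb EW_2\le d^2\theta^2/2$. Since $0\le\varphi\le d$,
$$e((1-\theta)t)\le(1-\theta)e(t)+d^3\theta^2+6\big(\mathbb E(\varphi(x)-\varphi(x'))^2\big)^{1/2}.$$

Given $I$, the function $\varphi$ is a ratio of polynomials of degree at most $2d$. The set $K$ is a random subset of the complement of $I$, of density $\theta t/(1-t+\theta t)\le t$. So Lemma 4 gives
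$$\mathbb E[(\varphi(x)-\varphi(x'))^2\mid I]\le2\sum_S\min(1,t|S|)\,\hat\varphi(S)^2=O(d^3\sqrt t).$$
Iterating from $t_0$ down to $\delta=(1-\theta)^jt_0$, we obtain
$$e(\delta)\le d\delta/t_0+d^3\theta+O(d^{3/2}t_0^{1/4}/\theta).$$
We may assume $\delta\le2^{-9}$. Take $\theta=\delta^{1/9}$ and choose $j$ so that $t_0\in[\delta^{8/9},2\delta^{8/9}]$. ∎

## 4. Few coordinates determine the order of magnitude

The next proof uses hypercontractivity in the manner of Friedgut's junta theorem [Fri].

**Lemma 6.** *Let $\delta,\varepsilon\in(0,\frac12]$. There are $H\subseteq[n]$ and $B\ge1$, with $|H|,B\le\exp(\mathrm{poly}(d/\delta\varepsilon))$, such that the following holds. With $R=[n]\setminus H$, a $\delta$-random subcube $[x,F]$ satisfies*
$$\Pr\big[\|p\|_{[x,F\cup R]}>B\|p\|_{[x,F]}\big]\le3\varepsilon .$$

*Proof.* Put $I_i(C)=\sum_{S\ni i}\widehat{p_C}(S)^2/\|p\|_C^2$, so that $\sum_iI_i(C)\le d$. Set
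$$A=\frac{16}{\varepsilon\delta^d},\quad w_0=\frac{A^{-d}}{d+1},\quad \beta=\frac{\varepsilon\delta^{2d}w_0^2}{4d},\quad a=\frac{\delta\,9^{-d}}8,\quad \omega=\Big(\frac{\varepsilon a^2\beta}{2d}\Big)^{5/\delta^2}.$$
Let $\mathcal E_i$ be the set of subcubes with $I_i\ge\beta/2$. Let $u_i$ be its probability for a $(\delta/2)$-random subcube. Then $\sum_iu_i\le2d/\beta$, so the set $H=\{i:u_i>\omega\}$ has the required size.

*Step 1: coordinates in $R$ have small influence on $C=[x,F\cup R]$.* Form $C'\subseteq C$ as follows. Keep each free coordinate in $H$ free with probability $1/2$, keep each coordinate in $R$ free with probability $\delta/2$, and assign the other free coordinates uniformly. Then $C'$ is a $(\delta/2)$-random subcube. Let $C''$ be an independent copy of $C'$ given $C$.

Suppose $i\in R$ and $I_i(C)\ge\beta$. Condition on $C$ and on a free set for $C'$ that contains $i$. Put $Y=\|p\|_{C'}^2$ and $X=I_i(C')Y$. By (1), $\mathbb EX\ge\beta\,\mathbb EY$, and therefore $\mathbb E[X\mathbf 1_{X\ge\beta Y/2}]\ge\mathbb EX/2$. Cauchy–Schwarz and (H1) give $\Pr[X\ge\beta Y/2]\ge9^{-d}/4$. Thus $\Pr[C'\in\mathcal E_i\mid C]\ge a$, and
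$$a^2\Pr[I_i(C)\ge\beta]\le\Pr[C',C''\in\mathcal E_i].$$

View subcubes as points of $\{\pm1,*\}^n$. The transition from $C'$ to $C''$ is a product of positive semidefinite Markov operators, one per coordinate. From every state, each of these operators resamples from a fixed law with probability at least $\delta/2$, namely when the coordinate is free in $C$. So its nontrivial eigenvalues lie in $[0,1-\delta/2]$. By (H2) with $\lambda=\delta/2$ and $q=2+\delta^2/2$,
$$\Pr[C',C''\in\mathcal E_i]\le\big\|T_{\sqrt{1-\delta/2}}\,\mathbf 1_{\mathcal E_i}\big\|_2^2\le u_i^{1+\delta^2/5}.$$
Summing over $i\in R$ gives $\Pr[\max_{i\in R}I_i(C)\ge\beta]\le\varepsilon$.

*Step 2: restricting $R$.* Fix $C$ with $I_i(C)<\beta$ for all $i\in R$. Write $q=p_C/\|p\|_C=\sum_jq_j$, where the monomials of $q_j$ have exactly $j$ variables from $R$. Choose $j$ to maximize $A^j\|q_j\|^2$, and put $w=\|q_j\|^2$. Then $w\ge w_0$ and $\sum_{l>j}\|q_l\|^2\le2w/A$.

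After restriction to $[x,F]$, the part of $q$ with exactly $j$ variables from $F\cap R$ is $q'+q''$. Here $q'$ comes from $q_j$, and $q''$ comes from the $q_l$ with $l>j$. The random variable
$$\|q'\|^2=\sum_S\hat q_j(S)^2\,\mathbf 1[S\cap R\subseteq F]$$
has mean $\delta^jw$ and variance at most $\sum_{i\in R}I_i(C)^2\le d\beta$. Also $\mathbb E\|q''\|^2\le2w/A$.

By Chebyshev's and Markov's inequalities, except with probability $2\varepsilon$ we have $\|q'\|^2\ge\delta^dw/2$ and $\|q''\|^2\le\delta^dw/8$. In that case $\|q\|_{[x,F]}^2\ge\delta^dw_0/8$. Take $B=(8/\delta^dw_0)^{1/2}$. ∎

## 5. Smooth functions and their truncations

For $r\ge1$, call $f$ *$r$-smooth* if $\|f\|\le1$ and $\|f^{>D}\|\le2^{1-D/r}$ for all real $D\ge0$.

**Lemma 7.** *Let $K$ be a $\tau$-random set. Suppose each $f_K$ has $\|f_K\|\le1$ and has degree at most $d$ in the variables $x_K$. Then $f=\mathbb E_Kf_K$ is $(4d/\tau)$-smooth.*

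*Proof.* By Cauchy–Schwarz, $\hat f(S)^2\le\Pr[|S\cap K|\le d]\cdot\mathbb E_K\hat f_K(S)^2$. The probability is at most $2^d(1-\tau/2)^{|S|}$. Hence $\|f^{>D}\|\le2^{d/2}e^{-\tau D/4}$. The left side is at most $1$, so it is also at most the $d$-th root of this bound. ∎

**Lemma 8.** *If $f_1,\dots,f_m$ are $r$-smooth and $|f_i|\le1$, then $f=\prod_if_i$ is $O(m^3r)$-smooth.*

*Proof.* Let $C$ be a $\theta$-random subcube with $\theta=1/(32mr)$. Put $Z_i=\sum_S(32m)^{|S|}\widehat{(f_i)_C}(S)^2$. By (1) and smoothness,
$$\mathbb EZ_i\le\sum_Se^{|S|/r}\hat f_i(S)^2\le12 .$$

Let $j$ be an integer with $2^j\ge m$. Except with probability $12m4^{-j}$, all $Z_i$ are at most $4^j$. In that case (H1) gives $\|(f_i)_C^{>j}\|_{2m}\le2^{-j}$. By Hölder's inequality, $\prod_i(f_i)_C^{\le j}$ is then within $(1+2^{-j})^m-1\le2m2^{-j}$ of $f_C$ in $L^2$. This product has degree at most $mj$. Using $|f|\le1$ on the exceptional subcubes,
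$$\sum_S\hat f(S)^2\Pr[\mathrm{Bin}(|S|,\theta)>mj]=\mathbb E\|f_C^{>mj}\|^2\le16m^24^{-j}.$$
This bound is trivial when $2^j<m$.

The binomial probability is at least $1/2$ when $\theta|S|\ge mj+1$. Taking $j=\lfloor\theta D/m\rfloor-1$ gives $\|f^{>D}\|\le24m\,2^{-D/(32m^2r)}$. As before, we may take the $\log_2(24m)$-th root of this bound. ∎

For an integer $\kappa$, put
$$\Theta f=f^{\le\kappa},\qquad \tilde f=\max(-2,\min(2,\Theta f)).$$
If $\mu$ is $2\kappa$-wise independent, then $\mathbb E_\mu\Theta f=\mathbb Ef$ and $\mathbb E_\mu(\Theta f)^2\le\|f\|^2$. The operator $\Theta$ does not increase the degree in any set of variables.

**Lemma 9.** *Let $r,m,b\ge1$, let $\kappa\ge\mathrm{poly}(r,m,b)$, and let $\mu$ be $2\kappa$-wise independent.*

*(a) If $f,g$ are $r$-smooth and $|g|\le1$, then $\mathbb E_\mu|\Theta(fg)-\Theta f\cdot\Theta g|\le2^{-b}$.*

*(b) For at most $m$ functions $f_i$ that are $r$-smooth and satisfy $|f_i|\le1$,*
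$$\Big|\mathbb E_\mu\prod_i\tilde f_i-\mathbb E\prod_if_i\Big|\le2^{-b}.$$

*Proof.* (a) Put $D=\lfloor\sqrt\kappa\rfloor$, $P=f^{\le D}$, $g_1=g^{\le\kappa-D}$ and $g_2=g^{\le\kappa+D}-g_1$. Then $\Theta(Pg)=Pg_1+\Theta(Pg_2)$, so
$$\Theta(fg)-\Theta f\,\Theta g=\Theta((f-P)g)+\Theta(Pg_2)+P(g_1-\Theta g)+(P-\Theta f)\Theta g .$$
By Cauchy–Schwarz and $2\kappa$-wise independence, the four terms have $L^1(\mu)$ norms at most $\|f^{>D}\|$, $\|Pg_2\|$, $\|g^{>\kappa-D}\|$ and $\|f^{>D}\|$. By Hölder's inequality and (H1),
$$\|Pg_2\|\le\|P\|_{2\kappa+2}\|g_2\|_{2+2/\kappa}\le(2\kappa+1)^{D/2}e^2\,2^{1-(\kappa-D)/r}.$$
All four bounds are below $2^{-b-2}$ once $\kappa\ge\mathrm{poly}(r,b)$.

(b) Pad the list to length $m$ with copies of $1$. Put $N=2m+\lceil b\rceil+5$ and $G_j=f_1\cdots f_j$. By Lemma 8, part (a) applies to all the products $G_{j-1}\cdot f_j$, and to all $f_i^{j-1}\cdot f_i$ with $j\le N$. So for $\kappa\ge\mathrm{poly}(r,N)$, outside an event of $\mu$-probability $4^{-N}$, all the corresponding errors in (a) are at most $2^{-N}$.

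Suppose this holds at a point where $|\Theta f_i|>2$. Then $|\Theta(f_i^j)|\ge2|\Theta(f_i^{j-1})|-1$ for each $j$, so $|\Theta(f_i^N)|>2^{N-1}$. By Chebyshev's inequality, this has probability at most $4^{1-N}$.

Hence, outside an event of probability $5m4^{-N}$, we have $\tilde f_i=\Theta f_i$ for all $i$, and
$$\Big|\Theta G_m-\prod_i\tilde f_i\Big|\le2^{m-N}.$$
Both functions have $L^2(\mu)$ norm at most $2^m$. Their expectations therefore differ by at most $2^{m-N}(1+2\sqrt{5m})\le2^{-b}$. Finally, $\mathbb E_\mu\Theta G_m=\mathbb EG_m$. ∎

## 6. Anchors

In this section subcubes lie in $\{\pm1\}^H$. Fix $h\ge\max(|H|,2)$ and put
$$\Lambda=4(4h)^d .$$
Let $v$ be a polynomial of degree at most $d$ on a subcube $C$, with values in a normed space. Put $M_v(C)=\max_C\|v\|$. For a set $S$ of free coordinates, define
$$\partial_Sv(y)=\mathbb E_{z\in[y,S]}\Big[v(z)\prod_{i\in S}z_i\Big].$$
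Call $S$ an *anchor* of $v$ on $C$ if $|S|\le d$ and $\|\partial_Sv(y)\|\ge M_v(C)/\Lambda$ for every $y\in C$.

**Lemma 10.** *An anchor always exists. If $S$ is an anchor on $C$ and is free in a subcube $C'\subseteq C$, then $S$ is an anchor on $C'$, and*
$$M_v(C)\le\Lambda\,\mathbb E_{y\in C'}\|v(y)\|\le\Lambda M_v(C').$$
*In particular, the maximum of $\|v\|$ on $C$ is at most $\Lambda$ times its mean on $C$.*

*Proof.* Let $c_T$ be the Fourier coefficients of $v$ on $C$. Choose $S$ with $|S|\le d$ to maximize $(4h)^{|S|}\|c_S\|$. Since $(1+1/(4h))^h<3/2$, everywhere on $C$ we have
$$\|\partial_Sv-c_S\|\le\sum_{T\supsetneq S}\|c_T\|\le\|c_S\|/2 .$$
Also $M_v(C)\le\sum_T\|c_T\|\le2(4h)^d\|c_S\|$. So $S$ is an anchor. The other claims follow from $M_v(C')\le M_v(C)$ and $\|\partial_Sv(y)\|\le\mathbb E_{z\in[y,S]}\|v(z)\|$. ∎

Now let $v$ be defined on all of $\{\pm1\}^H$, and let $K,K'$ be independent $\tau$-random subsets of $H$. Call $[y,J]$ *stable* if
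$$\Pr_{K,K'}\big[v\text{ has an anchor on }[y,J\cup K\cup K']\text{ contained in }J\big]\ge\tfrac12 .$$
The next argument is modeled on the switching lemma [Hås], with anchors in place of terms.

**Lemma 11.** *If $m$ is a positive integer and $32dm\tau\le\delta$, then a $\delta$-random subcube is unstable with probability at most $3\cdot2^{-m}$.*

*Proof.* Let $[y,J]$ be $\delta$-random. Independently choose disjoint sets $K_1,\dots,K_m$, placing each coordinate in each one with probability $2\tau-\tau^2$, independently across coordinates. Each $K_j$ is distributed as $K\cup K'$. Put $F=J\cup\bigcup_jK_j$. Given $y$ and $F$, the elements of $F$ lie outside $J$ independently, each with probability at most $2m\tau/\delta\le1/(16d)$.

Fix one anchor for every subcube, and start with $Q=\emptyset$. While the anchor of $[y,F\setminus Q]$ is not contained in $J$, add to $Q$ its least element outside $J$. Given $y$ and $F$, there are at most $d^l$ possible sequences for the first $l$ added elements. These elements are distinct and lie outside $J$. Thus $\Pr[|Q|\ge l]\le16^{-l}$.

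Call $j$ *bad* if $[y,J\cup K_j]$ has no anchor contained in $J$. By Lemma 10, $K_j$ meets $Q$ for every bad $j$. So the probability that at least $m/4$ indices are bad is at most $2^{-m}$. For an unstable $[y,J]$, the expected number of bad indices exceeds $m/2$. Hence at least $m/4$ are bad with conditional probability at least $1/3$. ∎

## 7. The transfer theorem

Let $p$ have degree at most $d$, and let $[n]=H\sqcup R$. Define
$$v(y)=p(y,\cdot)\in L^2(\{\pm1\}^R),\qquad y\in\{\pm1\}^H,$$
and write $M=M_v$. For a subcube of $\{\pm1\}^n$, $M$ refers to its projection onto $H$. Keep $h$ and $\Lambda$ from §6.

**Theorem 12.** *Let $\delta,\gamma\in(0,\frac12]$. For each $J\subseteq[n]$, let $g_J:\{\pm1\}^n\to[0,1]$ satisfy:*

- *$g_J$ does not depend on $x_J$;*
- *$g_J(x)=0$ unless $M([x,J])\le1$;*
- *$g_J$ and $g_Jp$ are $r$-smooth.*

*Let $\kappa\ge\mathrm{poly}(d,r,1/\delta,\log h,\log(1/\gamma))$. Let $x$ be $2\kappa$-wise independent and let $J$ be an independent $\delta$-random set. Then the event*
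$$\mathcal B=\left\{|\Theta g_J(x)|\ge\gamma\ \text{ and }\ \left|p(x)-\frac{\Theta(g_Jp)(x)}{\Theta g_J(x)}\right|>\gamma\right\}$$
*has probability at most $\gamma$.*

No bound on $\|p\|$ is assumed. The proof occupies the rest of this section.

### Parameters

For a positive integer $m$, set
$$\tau=\frac{\delta}{32dm},\qquad \theta=\frac{\tau(1-\delta)}{\delta+\tau(1-\delta)}\le\frac\tau\delta,\qquad \ell=1+\Big\lceil\frac1\tau\ln\frac{4h}\delta\Big\rceil,\qquad L=2^{11}\ell .$$
Then
$$(1-d\theta)^L\ge\rho:=\exp\Big(-2^{13}\,\frac d\delta\,\ln\frac{4h}\delta\Big).$$
The important point is that $\rho$ does not depend on $m$. We can therefore choose $m=\mathrm{poly}(d,1/\delta,\log h,\log(1/\gamma))$ such that
$$3L\,2^{-m}+e^{-L/2^{13}}\le\gamma^3\rho/4. \tag{2}$$

Put $\zeta=\gamma\rho/(3L)$ and $\eta=\gamma(2\Lambda)^{-L}/2$. Choose $b$ so that
$$4^L2^{-b}\le\frac{\gamma^3\rho}{12},\qquad \frac{8L\,2^L\Lambda^{L+1}}{\zeta^2\eta}\,2^{-b}\le\frac{\gamma\rho}3. \tag{3}$$
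Finally, let $r'=\max(r,4d/\tau)$. Take $\kappa\ge d$ so large that $2^{1-\kappa/r'}\le2^{-b}$ and Lemma 9 holds with parameters $(r',4L+2,b)$. The required sizes of $b$ and $\kappa$ are polynomial in the parameters of the theorem.

### The chains

States are subcubes of $\{\pm1\}^H$, and $\pi$ denotes the law of a $\delta$-random one. Each chain starts at $C_0=[x_H,J\cap H]$ and runs for $L$ steps. The vector $x_R$ never changes.

Step $j$ makes a proposal in two stages.

1. Free a $\tau$-random set of coordinates in $C_{j-1}$, obtaining $C_j^+\supseteq C_{j-1}$.
2. Independently fix each free coordinate of $C_j^+$, with probability $\theta$, to a uniform sign. This gives $C_j'\subseteq C_j^+$.

If the proposal is accepted, then $C_j=C_j'$. Otherwise $C_j=C_{j-1}$. By the choice of $\theta$, if $C_{j-1}\sim\pi$, then $C_{j-1}$ and $C_j'$ are independent and identically distributed given $C_j^+$.

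For $C\subseteq C^+=[y,F]$ and a $\tau$-random set $K'\subseteq H$, define
$$\alpha(C,C^+)=\Pr_{K'}\big[v\text{ has an anchor on }[y,F\cup K']\text{ that is free in }C\big].$$
Define $\beta_j(C,C^+)$ in the same way, with the additional requirement $M([y,F\cup K'])\le\Lambda^j$.

Once the free sets of $C$ and $C^+$ are fixed, $\alpha$ and $\beta_j$ are functions of $y$. We regard them as functions on $\{\pm1\}^n$ that do not depend on the coordinates in $F\cup R$, and we apply $\Theta$ and the tilde in this sense. By Lemma 7, the functions $\alpha$, $\beta_j$ and $\Lambda^{-j}\beta_jp$ are $r'$-smooth. For the last of these, the norm condition holds because the event defining $\beta_j$ forces $\|v(y)\|\le\Lambda^j$.

We use three acceptance rules.

- The *true chain* starts from uniform $x$ and accepts with probability
$$\alpha(C_{j-1},C_j^+)^2\,\alpha(C_j',C_j^+)^2/16 .$$
- The *surrogate chain* starts from the given $x$ and accepts with probability
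$$A_j=\tilde\beta_j(C_{j-1},C_j^+)^2\,\tilde\alpha(C_j',C_j^+)^2/16\in[0,1].$$
- For $\sigma\in\{0,1\}^L$, the *$\sigma$-chain* starts from the given $x$ and accepts exactly when $\sigma_j=1$.

For any function $X$ of the whole run,
$$\mathbb E_{\rm sur}X=\sum_\sigma\mathbb E_\sigma\Big[X\prod_{\sigma_j=1}A_j\prod_{\sigma_j=0}(1-A_j)\Big]. \tag{4}$$
In particular, $\Pr_{\rm sur}[\mathcal E]\le\sum_\sigma\Pr_\sigma[\mathcal E]$ for every event $\mathcal E$.

In a $\sigma$-chain, the free sets (including $J$) are independent of $x$ and of the fresh signs. Given these sets, the fixed coordinates of each subcube are specified distinct entries of
$$\xi=(x,w^1,\dots,w^L),$$
where the uniform vector $w^j$ supplies the signs at step $j$. The vector $\xi$ is $2\kappa$-wise independent. Selecting distinct coordinates preserves smoothness and commutes with $\Theta$.

### Step 1: the surrogate chain moves often

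Let $\mathcal S$ be the event that fewer than $\ell$ proposals are accepted.

First consider the true chain. Its acceptance probability is symmetric in $C_{j-1}$ and $C_j'$, so every $C_j$ has law $\pi$. From a stable state $C$, we have $\mathbb E\,\alpha(C,C^+)\ge1/2$. An anchor has at most $d$ elements, so
$$\mathbb E[\alpha(C',C^+)\mid C,C^+]\ge(1-d\theta)\,\alpha(C,C^+)\ge\alpha(C,C^+)/2 .$$
By Jensen's inequality, $\mathbb E[\alpha(C,C^+)\alpha(C',C^+)]\ge1/8$, and a step from a stable state is accepted with probability at least $2^{-10}$. Lemma 11, a Chernoff bound and (2) give
$$\Pr_{\rm true}[\mathcal S]\le\gamma^3\rho/4 .$$

Now apply (4) to $X=\tilde g_J(x)^2\mathbf 1_{\mathcal S}$ and expand the products. There are at most $4^L$ terms, with coefficients at most $1$ in absolute value. Given the free sets, each term is a product of at most $4L+2$ factors of the form $\tilde f(\xi)$, where $f$ is $r'$-smooth and $|f|\le1$. By Lemma 9(b), removing all tildes and making $x$ uniform changes the sum by at most $4^L2^{-b}$.

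The resulting sum equals $\mathbb E_{\rm true}[g_J(x)^2\mathbf 1_{\mathcal S}]$. Indeed, $g_J(x)\ne0$ implies $M(C_0)\le1$. If $M(C_{j-1})\le\Lambda^{j-1}$, then Lemma 10 gives $\beta_j(C_{j-1},C_j^+)=\alpha(C_{j-1},C_j^+)$. It also gives $M(C_j)\le\Lambda^j$ on every run of positive weight. So by induction the weights are those of the true chain.

Using (3) and Markov's inequality, we conclude that
$$\Pr_{\rm sur}\big[|\Theta g_J(x)|\ge\gamma\text{ and }\mathcal S\big]\le\gamma\rho/3. \tag{5}$$

### Step 2: local estimates of $p$ are consistent and eventually correct

Abbreviate $\beta_j=\beta_j(C_{j-1},C_j^+)$, and put $\beta_0=g_J$ and $C_0^+=C_0$. For $0\le j\le L$, the function $\Theta\beta_j$ takes a constant value $c_j$ on $C_j^+\times\{x_R\}$. Define
$$P_j(y)=\Theta(\beta_jp)(y,x_R)/c_j\qquad(y\in C_j^+),$$
with $P_j=0$ if $c_j=0$. Also write $P(y)=p(y,x_R)$.

Two facts about $P_j$ matter. It has degree at most $d$ on $C_j^+$, and it is determined before $C_j'$ is drawn.

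Call $j$ *active* if $|c_j|\ge\zeta$. Let $j^-$ be the last accepted step before $j$, or $0$ if there is none. Then $C_{j-1}\subseteq C_{j^-}^+\cap C_j^+$. Define three failure events.

- $\mathcal F_1$: some accepted step is inactive.
- $\mathcal F_2$: for some $j$, both $j$ and $j^-$ are active and $\max_{C_{j-1}}|P_{j^-}-P_j|>\eta$.
- $\mathcal F_3$: some active step $j$, preceded by at least $\ell-1$ accepted steps, has $\max_{C_j^+}|P-P_j|>\eta$.

An inactive step is accepted with probability at most $\zeta^2/4$. Hence
$$\Pr_{\rm sur}[\mathcal F_1]\le\gamma\rho/3. \tag{6}$$
We bound the other two events in a fixed $\sigma$-chain and at a fixed step $j$.

*The event $\mathcal F_2$.* Put $i=j^-$ and condition on the free sets. A uniform point of $C_{j-1}$, together with $x_R$, is $2\kappa$-wise independent. At this point, if $i$ and $j$ are active,
$$c_ic_j(P_i-P_j)=\Theta\beta_j\cdot\Theta(\beta_ip)-\Theta\beta_i\cdot\Theta(\beta_jp).$$
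By Lemma 9(a), each product on the right is within $\Lambda^L2^{-b}$ of $\Theta(\beta_i\beta_jp)$ in $L^1$. By Lemma 10, the maximum of $|P_i-P_j|$ on $C_{j-1}$ is at most $\Lambda$ times its mean. So the failure probability is at most
$$2\Lambda^{L+1}2^{-b}/(\zeta^2\eta).$$

*The event $\mathcal F_3$.* Given $(x,J)$, the coordinates in $H$ evolve independently. A coordinate forgets its initial state once it belongs to the $\tau$-random set of an accepted step. After at least $\ell-1$ accepted steps, its law is within $(1-\tau)^{\ell-1}\le\delta/(4h)$ of stationarity in total variation. The stationary atoms have mass at least $\delta/2$. So the conditional law of $C_{j-1}$ is at most $(1+1/(2h))^h\pi\le2\pi$.

The failure at step $j$ depends only on $C_{j-1}$, $C_j^+$ and $x_R$. At the cost of a factor $2$, we may therefore assume that $C_{j-1}\sim\pi$ independently of $x_R$. Given the free sets, a uniform point $y\in C_j^+$ is then uniform in $\{\pm1\}^H$ and independent of $x_R$.

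Put $u=\beta_j-\Theta\beta_j$ and $u'=\beta_jp-\Theta(\beta_jp)$. Then $\|u\|\le2^{-b}$ and $\|u'\|\le\Lambda^L2^{-b}$. The function $u$ depends only on $y$. The functions $p$ and $u'$ have degree at most $d$ in $x_R$. So for each $y$, their second moments over $x_R$ equal the uniform ones.

If $j$ is active and $\beta_j(y)=0$, then $|u(y)|\ge\zeta$. This has probability at most $2^{-b}/\zeta$. If $\beta_j(y)>0$, then $\|v(y)\|\le\Lambda^L$, and therefore
$$\mathbb E\big[\mathbf 1_{\beta_j>0}\,|u'-pu|\big]\le2\Lambda^L2^{-b}.$$
For active $j$ we have $c_j(P-P_j)=u'-pu$. Apply Lemma 10 and Markov's inequality again. Including the factor $2$, the failure probability is at most
$$6\Lambda^{L+1}2^{-b}/(\zeta^2\eta).$$

Summing over $j$ and $\sigma$, and using (3) and (4), gives
$$\Pr_{\rm sur}[\mathcal F_2\cup\mathcal F_3]\le\gamma\rho/3. \tag{7}$$

### Step 3: an initial error persists

Run the surrogate chain. After $C_j^+$ is drawn, choose an anchor of $P-P_j$ on $C_j^+$. Call step $j$ *lucky* if this anchor is free in $C_j'$. Given the past, this has probability at least $1-d\theta$. So for every initial $(x,J)$, all steps are lucky with probability at least $\rho$.

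Suppose that $\mathcal B$ holds, that all steps are lucky, and that none of $\mathcal S,\mathcal F_1,\mathcal F_2$ occurs. For $j=0$ and for each accepted step $j$, put
$$e_j=\max_{C_j}|P-P_j|.$$
All these indices are active, and $e_0>\gamma$. For an accepted step $j$, Lemma 10 gives
$$e_j\ge\Lambda^{-1}\max_{C_j^+}|P-P_j|\ge\Lambda^{-1}(e_{j^-}-\eta).$$
By induction, $e_j\ge\gamma(2\Lambda)^{-j}\ge2\eta$. At the $\ell$-th accepted step, this means that $\mathcal F_3$ occurs.

Therefore $\rho\Pr[\mathcal B]$ is at most the sum of (5), (6) and (7), which is at most $\gamma\rho$. This proves Theorem 12. ∎

## 8. Proof of Theorem 1

Subtract a tiny positive constant from each $p_i$. This leaves $f$ unchanged and ensures that no $p_i$ vanishes on the cube. For small $\varepsilon$ and $\kappa\ge\mathrm{poly}(ds/\varepsilon)$, we show that every $2\kappa$-wise independent $\mu$ satisfies
$$\mathbb E_\mu f\ge\mathbb Ef-O(s\varepsilon). \tag{8}$$
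Applying (8) also to $1-f$ and rescaling $\varepsilon$ proves the theorem.

**Good subcubes.** Choose $\delta=(\varepsilon/d)^{O(1)}$ so that the bound in Theorem 5 is at most $\varepsilon^6$ at density $2\delta-\delta^2$. Apply Lemma 6 at this density to each $p_i$. We obtain sets $H_i$ and common bounds $B$ and $h\ge\max(2,\max_i|H_i|)$, both at most $\exp(\mathrm{poly}(d/\varepsilon))$. Define $v_i$ and $M_i$ from $p_i$ and $H_i$ as in §7.

Let $a_i=a_i(C)$ be the mean of $p_i$ on a subcube $C$. Call $C$ *good* if $\Phi(\mathbf 1[a_1>0],\dots,\mathbf 1[a_s>0])=1$ and, for every $i$,
$$\operatorname{Var}_Cp_i\le\varepsilon^2a_i^2,\qquad \varepsilon|a_i|\le M_i(C)\le2\Lambda B|a_i| .$$

Let $x$ be uniform, let $J,K$ be independent $\delta$-random sets, and put $C=[x,J\cup K]$. Let $C^{(i)}$ be $C$ with all coordinates outside $H_i$ freed. For each $i$, the following hold except with probability $O(\varepsilon)$.

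- By Theorem 5, $\operatorname{Var}_Cp_i\le2\varepsilon^5a_i^2$.
- Since $x$ is uniform in $C$, Chebyshev's inequality then gives $|p_i(x)/a_i-1|\le\varepsilon^2$.
- By Lemmas 10 and 6, $M_i(C)\le\Lambda\|p_i\|_{C^{(i)}}\le\Lambda B\|p_i\|_C\le2\Lambda B|a_i|$.
- Since $\mathbb E[\|p_i\|_C^2\mid C^{(i)}]\le M_i(C)^2$, Markov's inequality gives $\varepsilon|a_i|\le M_i(C)$.

So, except with probability $O(s\varepsilon)$, either $f(x)=0$, or $C$ is good and $|p_i(x)/a_i-1|\le\varepsilon^2$ for all $i$.

**Labels.** For $u\in[0,1)$, the *label* $t=(t_1,\dots,t_s)$ of a good subcube is obtained by rounding each $|a_i|$ down to the grid $\{e^{\varepsilon(j+u)}:j\in\mathbb Z\}$ and keeping the sign of $a_i$. Define
$$g_{t,J}(x)=\Pr_K\big[[x,J\cup K]\text{ is good with label }t\big].$$
Then $\sum_tg_{t,J}\le1$.

The quantity $\sum_tg_{t,J}(x)^2$ is the probability that two independent choices of $K$ give good subcubes with the same label. A uniformly random $u$ separates two numbers with ratio $1+O(\varepsilon^2)$ with probability $O(\varepsilon)$. We can therefore fix $u$ so that
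$$z:=\mathbb E_J\,\mathbb E\sum_tg_{t,J}^2\ge\mathbb Ef-O(s\varepsilon). \tag{9}$$

We claim that the number $N$ of labels that occur is at most $\exp(\mathrm{poly}(ds/\varepsilon))$. The positive function $w(y)=\|v_i(y)\|^2$ is a linear form in the $\pm1$ vector of monomials of degree at most $2d$ in $y$. This vector has length $N_0\le(h+1)^{2d}$.

Suppose $w(y_{j+1})>N_0\cdot N_0!\cdot w(y_j)$ along a sequence of points. Then their monomial vectors are linearly independent. Otherwise, Cramer's rule would express the first dependent vector through the earlier ones with coefficients of absolute value at most $N_0!$, contradicting the growth of $w$.

So the values of $w$ are covered by $N_0$ intervals of the form $[a,N_0\cdot N_0!\cdot a]$. Each $|t_i|$ is within a factor $4\Lambda B/\varepsilon$ of a value of $\sqrt w$, and the claim follows. If $N=0$, then (9) already gives (8), so assume $N\ge1$.

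**Passing to $\mu$.** Put $\gamma=\min(\varepsilon/N,\,1/(8\Lambda B))$. For each label $t$ and each $i$, apply Theorem 12 to the polynomial $p_i/(4\Lambda Bt_i)$, the set $H_i$ and the functions $g_{t,J}$. The support condition follows from goodness, and smoothness with $r=4d/\delta$ follows from Lemma 7. Thus for $x\sim\mu$, except with probability $\gamma$,
$$|\Theta g_{t,J}|\ge\gamma\quad\Longrightarrow\quad\left|\frac{p_i}{t_i}-\frac{\Theta(g_{t,J}\,p_i/t_i)}{\Theta g_{t,J}}\right|\le\frac12. \tag{10}$$

Put $\psi_{t,J,i}=g_{t,J}\cdot(p_i/t_i-1)$. On a good subcube with label $t$, the mean of $(p_i/t_i-1)^2$ is $O(\varepsilon^2)$. Since $g_{t,J}^2\le g_{t,J}$,
$$\mathbb E_\mu(\Theta\psi_{t,J,i})^2\le\|\psi_{t,J,i}\|^2\le O(\varepsilon^2)\,\mathbb Eg_{t,J}. \tag{11}$$

Suppose $f(x)=0$. Then for each label $t$ there is an $i$ with $p_i(x)/t_i<0$. If (10) holds for this pair and $|\Theta g_{t,J}|\ge\gamma$, then $|\Theta\psi_{t,J,i}|\ge|\Theta g_{t,J}|/2$. Define
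$$Z=\sum_t\tilde g_{t,J}(x)^2 .$$
By (11) and $\tilde g_{t,J}^2\le4$,
$$\mathbb E_{J,\mu}[Z(1-f)]\le O(s\varepsilon^2)+N\gamma^2+4sN\gamma=O(s\varepsilon).$$

Apply Lemma 9(b) with $2^{-b}\le\varepsilon/N^2$, and use $0\le\sum_tg_{t,J}^2\le1$. This gives
$$\mathbb E_{J,\mu}Z\ge z-\varepsilon,\qquad \mathbb E_{J,\mu}Z^2\le z+\varepsilon .$$
Finally, $(f-Z)^2\ge0$ gives the pointwise inequality
$$f\ge2Z-Z^2-2Z(1-f).$$
Taking expectations yields $\mathbb E_\mu f\ge z-O(s\varepsilon)$, and (8) follows from (9).

The quantities $1/\delta$, $r$, $\log h$, $\log(1/\gamma)$ and $b$ are all $\mathrm{poly}(ds/\varepsilon)$. Hence so is the required $\kappa$. ∎

## 9. Proofs of the corollaries

**Corollary 2.** We may assume that the $p_i$ are nonconstant. For $\eta>0$, let $f_\eta(x)$ be the maximum of $\Phi(\sigma)$ over all $\sigma$ such that $\sigma_i=1$ when $p_i(x)>\eta$ and $\sigma_i=0$ when $p_i(x)<-\eta$. This is a function of $2s$ PTFs. It equals $1$ on a neighborhood of $f^{-1}(1)$ and is continuous almost everywhere. Fix $\eta$ so small that $\mathbb Ef_\eta(G)\le\mathbb Ef(G)+\varepsilon/4$.

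Let $X_i=N^{-1/2}\sum_{j\le N}x_{ij}$, where the $x_{ij}$ are uniform signs. Apply Theorem 1 and linear programming duality [Baz]. We obtain a polynomial $Q_N\ge f_\eta(X)$ in the signs, of degree at most $k=(ds/\varepsilon)^{O(1)}$, with
$$\mathbb EQ_N\le\mathbb Ef_\eta(X)+\varepsilon/4 .$$
After symmetrizing within each block, $Q_N=q_N(X)$ for a polynomial $q_N$ of degree at most $k$.

Since $Q_N\ge0$, Hölder's inequality and (H1) give $\|Q_N\|\le3^k\,\mathbb EQ_N\le2\cdot3^k$. As $N\to\infty$, the degree-$k$ moment matrix of $X$ converges to that of $G$, which is positive definite. So the coefficients of $q_N$ stay bounded. Let $q_+$ be a subsequential limit.

The supports of $X$ become dense in $\mathbb R^n$, so $q_+\ge f$ everywhere. By the central limit theorem, $\mathbb Eq_+(G)\le\mathbb Ef(G)+\varepsilon/2$. Applying the same argument to $1-f$ gives $q_-$. ∎

**Corollary 3.** We use the following standard fact [Tar, ABFR]. For any distribution $\nu$, an $\mathsf{AC}^0$ circuit of size $S$ and depth $D$ agrees with some real polynomial of degree $(\log(S/\eta))^{O(D)}$ outside a set of $\nu$-measure $\eta$.

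Let $\nu$ be the average of $\mu$ and the uniform distribution, and take $\eta=\varepsilon/(8S)$. Replace each circuit below the threshold gate by its polynomial. The result is a PTF of degree $(\log(S/\varepsilon))^{O(D)}$. It differs from the original function with probability at most $\varepsilon/4$ under each of the two distributions. Apply Theorem 1 with error $\varepsilon/2$. ∎

## References

- [ABFR] J. Aspnes, R. Beigel, M. Furst, S. Rudich. The expressive power of voting polynomials. *Combinatorica*, 1994.
- [Baz] L. Bazzi. Polylogarithmic independence can fool DNF formulas. *SIAM J. Comput.*, 2009.
- [Bra] M. Braverman. Polylogarithmic independence fools AC⁰ circuits. *J. ACM*, 2010.
- [DGJSV] I. Diakonikolas, P. Gopalan, R. Jaiswal, R. Servedio, E. Viola. Bounded independence fools halfspaces. *SIAM J. Comput.*, 2010.
- [DKN] I. Diakonikolas, D. Kane, J. Nelson. Bounded independence fools degree-2 threshold functions. FOCS 2010.
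- [Fri] E. Friedgut. Boolean functions with low average sensitivity depend on few coordinates. *Combinatorica*, 1998.
- [GOWZ] P. Gopalan, R. O'Donnell, Y. Wu, D. Zuckerman. Fooling functions of halfspaces under product distributions. CCC 2010.
- [Gre] A. Grebennikov. Optimal bound for the polynomial Littlewood–Offord problem. arXiv:2610.08708.
- [Hås] J. Håstad. Almost optimal lower bounds for small depth circuits. STOC 1986.
- [K1] D. Kane. $k$-independent Gaussians fool polynomial threshold functions. CCC 2011.
- [K2] D. Kane. A structure theorem for poorly anticoncentrated Gaussian chaoses and applications to the study of polynomial threshold functions. FOCS 2012.
- [KKL] V. Kabanets, D. Kane, Z. Lu. A polynomial restriction lemma with applications. STOC 2017.
- [KM] Z. Kelley, R. Meka. Random restrictions and PRGs for PTFs in Gaussian space. CCC 2022.
- [KSV] A. Klivans, K. Stavropoulos, A. Vasilyan. Sandwiching polynomials for geometric concepts with low intrinsic dimension. arXiv:2602.24178.
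- [MZ] R. Meka, D. Zuckerman. Pseudorandom generators for polynomial threshold functions. *SIAM J. Comput.*, 2013.
- [O'D] R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.
- [OST] R. O'Donnell, R. Servedio, L.-Y. Tan, with an appendix by D. Kane. Fooling Gaussian PTFs via local hyperconcentration. arXiv:2103.07809.
- [Raz] A. Razborov. A simple proof of Bazzi's theorem. *ACM Trans. Comput. Theory*, 2009.
- [ST] R. Servedio, L.-Y. Tan. Luby–Veličković–Wigderson revisited: improved correlation bounds and pseudorandom generators for depth-two circuits. arXiv:1803.04553.
- [STW] L. Slot, S. Tiegel, M. Wiedmer. Testably learning polynomial threshold functions. arXiv:2406.06106.
- [Tar] J. Tarui. Probabilistic polynomials, AC⁰ functions and the polynomial-time hierarchy. *Theoret. Comput. Sci.*, 1993.
- [YZ] P. Yao, M. Zhao. A pseudorandom generator for functions of low-degree polynomial threshold functions. ICALP 2025.
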